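\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\Nv}{\mathrm{N}v}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Sums of two cubes as perfect powers]{Sums of two cubes as perfect powers, via three-dimensional Galois representations}
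\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a sum of two coprime nonzero cubes is never a nonzero $n$th power with $n\geq 3$. We also sharpen a theorem of Bennett, Bruni and Freitas on the twisted equation
$$
A^3+B^3=q^\alpha C^p,\quad ABC\neq 0,\quad \gcd(A,B)=1 .
$$
They ruled out large prime exponents $p$ for primes $q$ outside a set whose counting function is expected to have order $\sqrt x\log x$. We replace this set by an explicit subset with counting function $O(\sqrt x)$, containing no prime congruent to $2$ or $5$ modulo $9$. Both proofs attach to a solution a hypergeometric Galois representation of dimension three.
\end{abstract}

\maketitle

\section{Introduction}

Among the generalized Fermat equations, one of the most studied is
\begin{equation}\label{start}
A^3+B^3=C^n .
\end{equation}
Throughout, a \emph{solution} is one in nonzero integers with $\gcd(A,B)=1$. The case $n=3$ goes back to Euler. For larger exponents the following was known.

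\begin{theorem}[Bruin \cite{Br}, Chen--Siksek \cite{CS}, Dahmen \cite{Dah}, Freitas \cite{Fr}, Kraus \cite{Kr}]\label{old}
Equation \eqref{start} has no solution if $3\le n\le 10^9$, or if $n$ lies in a certain set of primes of density about $0.844$.
\end{theorem}

The modular method stalls at the identity $1^3+2^3=3^2$. This produces an elliptic curve of conductor $72$, whose $p$-torsion has resisted being distinguished from that of the Frey--Hellegouarch curve for general $p$.

Bennett, Luca and Mulholland \cite{BLM} studied the twisted equation
\begin{equation}\label{ABC}
A^3+B^3=q^\alpha C^p,
\end{equation}
with $p$ and $q\geq5$ prime and $\alpha\geq1$, and showed that for most $q$ there is no such curve. Bennett, Bruni and Freitas reduced the exceptions to the union $S_0$ of the sets $S_1,\dots,S_8$ of primes $q\ge5$ of the following shapes.
$$
\begin{array}{c|l|l}
S_1 & 2^a3^b\pm1 & a\in\{2,3\}\text{ or }a\geq5,\ b\geq0\\
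S_2 & |2^a\pm3^b| & a\in\{2,3\}\text{ or }a\geq5,\ b\geq1\\
S_3 & (2^a+1)/3 & a\geq5\text{ odd}\\
S_4 & d^2+2^a3^b & a\in\{2,4\}\text{ or }a\geq8\text{ even},\ b\text{ odd}\\
S_5 & 3d^2+2^a & a\in\{2,4\}\text{ or }a\geq8\text{ even}\\
S_6 & (d^2+3^b)/4 & b,d\text{ odd}\\
S_7 & (3d^2+1)/4 & d\text{ odd}\\
S_8 & (3v^2-1)/2 & u^2-3v^2=-2
\end{array}
$$

\begin{theorem}[Bennett, Bruni, Freitas \cite{BBF}]\label{bbf}
If $q\notin S_0$ and $p\geq q^{2q}$, then \eqref{ABC} has no solution.
\end{theorem}

For many $q\in S_0$, the symplectic arguments of \cite{BBF} exclude certain congruence classes of exponents; see also Freitas and Mocanu \cite{FM}. Our aim is to exclude all large exponents even though an obstructing elliptic curve is present. The first result settles the untwisted equation.

\begin{theorem}\label{main1}
Equation \eqref{start} has no solution with $n\geq3$.
\end{theorem}

For the twisted equation, let $S'$ consist of $S_6$ and of the primes having a representation as in $S_1$, $S_2$ or $S_4$ with $a\le4$. Put
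$$
P=\{q\text{ prime}: q\equiv\pm1 \ (\mathrm{mod}\ 9),\ \text{ or }\ 4q=u^2+243v^2\text{ with }u,v\in\Z\}
$$
and
$$
S_*=S_5\cup S_7\cup S_8\cup(S'\cap P)\subset S_0 .
$$

\begin{theorem}\label{main2}
Let $q\geq5$ be a prime outside $S_*$. There is a constant $p_0(q)$ such that \eqref{ABC} has no solution with $p>p_0(q)$, for any $\alpha$. The number of elements of $S_*$ up to $x$ is $O(\sqrt x)$.
\end{theorem}

By comparison, the counting function of $S_0$ is expected in \cite{BBF} to have order $\sqrt x\log x$. Below $100$, Theorem \ref{bbf} applies only to $53$ and $83$, and Theorem \ref{main2} adds
$$
q=5,\ 11,\ 23,\ 29,\ 41,\ 47,\ 59,\ 97 .
$$
Every prime in $S_5\cup S_7\cup S_8\cup P$ is $1$ modulo $3$ or $8$ modulo $9$, so we obtain the following.

\begin{corollary}
If $q\geq5$ is prime and $q\equiv2$ or $5\pmod 9$, then \eqref{ABC} has no solution for sufficiently large $p$.
\end{corollary}

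The optimal form of Theorem \ref{main2} would have $S_7\cup S_8$ in place of $S_*$. We do not reach it; Section \ref{sets} explains what is in the way. For $q\in S_0\setminus S_*$ our proof gives no value for $p_0(q)$, since it appeals to Faltings' theorem. It also uses the preprint \cite{BLL}. Neither of these enters the proof of Theorem \ref{main1}.

Darmon \cite{Da00} proposed using rigid local systems of rank two as Frey representations, and Golfieri Madriaga and Pacetti \cite{GP} recast this in terms of hypergeometric motives. We use the system of rank three attached to ${}_3F_2(\frac19,\frac49,\frac79;1,1;t)$. Unlike the Frey--Hellegouarch curve, it contributes nothing to the level at $2$. For equation \eqref{start}, we lower the level and pass to characteristic $3$ in a compatible system, following Dieulefait \cite{Di} and Khare and Wintenberger \cite{KW}. Discriminant bounds, used in the manner of Tate \cite{Ta}, then give a contradiction. For equation \eqref{ABC} we also need automorphy over a fixed field. This comes from a chain of congruences between hypergeometric families, an idea due in rank two to Darmon \cite{Da99}.

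Section \ref{frey} recalls what the elliptic curve gives. Section \ref{hyp} constructs the hypergeometric representations, and Section \ref{three} applies them to a solution. Theorem \ref{main1} is proved in Section \ref{proof1}. Section \ref{aut} supplies the automorphy needed for Theorem \ref{main2}, whose proof occupies Sections \ref{proof2} and \ref{sets}.

\section{Frey--Hellegouarch curves}\label{frey}

To treat both equations together, we allow $q=1$ in \eqref{ABC}. Given a solution, arrange that $AC$ is even and $B\equiv(-1)^{C+1}\pmod4$, and let
$$
F:\ y^2=x^3+3ABx+B^3-A^3,\qquad \Delta=-432\,(A^3+B^3)^2 .
$$

\begin{lemma}\label{rank2}
Suppose that $p>10^7$, and that either $q=1$, or $p\geq q^{2q}$ and $p\nmid\alpha$. Then $F[p]\cong E[p]$ for an elliptic curve $E/\Q$ with a rational point of order $2$, and the following hold.
\begin{enumerate}
\item If $q=1$, then $E$ has conductor $72$ and $3\mid C$.
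\item If $q\geq5$, then $E$ lies in an isogeny class listed in \cite[Corollary 3.4]{BBF}. Its conductor is $18q$ if $C$ is even, and $36q$ or $72q$ if $C$ is odd.
\item We have $p\nmid C$. If $\ell\nmid6q$ is prime and $(\sqrt\ell+1)^2<p$, then $\ell\nmid C$ and $a_\ell(F)=a_\ell(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The existence of $E$ and parts (1) and (2) are in \cite[\S6]{Kr} and \cite[\S\S2--4]{BBF}. If $\ell\mid C$, then $a_\ell(E)\equiv\pm(\ell+1)\pmod p$, and otherwise $a_\ell(E)\equiv a_\ell(F)\pmod p$. The claims about $\ell$ follow from the Hasse bound. If $p\mid C$, then $a_p(E)\equiv\pm1\pmod p$, so $a_p(E)=\pm1$. But $a_p(E)$ is even.
\end{proof}

\section{Hypergeometric Galois representations}\label{hyp}

\subsection{Notation}
Write $e(x)=e^{2\pi ix}$, $\zeta_N=e(1/N)$, $\omega=\zeta_3$, $K=\Q(\omega)$ and $K_3=\Q_3(\omega)$. The $\ell$-adic valuation, normalized by $\nu_\ell(\ell)=1$, is $\nu_\ell$. The letter $\iota$ denotes an isomorphism $\Qbar_\ell\cong\mathbb C$, for varying $\ell$. Frobenius elements are geometric, $\epsilon$ is the cyclotomic character, and $\epsilon^{-1}$ has Hodge--Tate weight $1$.

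A three-dimensional representation $\rho$ of the Galois group of a CM field is \emph{polarized} if $\rho^c\cong\rho^\vee\otimes\epsilon^{-2}$. The dimension being odd, it is then totally odd in the sense of \cite{BLGGT}. A local representation is \emph{special} if it is upper triangular with diagonal $1,\epsilon^{-1},\epsilon^{-2}$.

By a \emph{system} we mean a weakly compatible system of semisimple polarized representations, pure of weight $2$, with Hodge--Tate weights $0,1,2$ at every embedding. By Patrikis and Taylor \cite[Corollary 2.2]{PT}, a system is strictly pure: at each finite place $v$, the Frobenius-semisimple Weil--Deligne representation is pure and independent of $\iota$, even when $v\mid\ell$.

Suppose that at some $v\mid3$, one member with $\ell\neq3$ has Frobenius eigenvalues in the ratio $1:\Nv:\Nv^2$. By purity the monodromy operator is a single Jordan block, and we say that the system is \emph{Steinberg} at $v$. Every member is then indecomposable, hence irreducible, on every open subgroup. The $3$-adic members are twists of special representations at $v$: the Frobenius slopes are $0,1,2$, so the flag defined by the monodromy operator is weakly admissible.

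\subsection{Construction}
Let $\ba=(a_1,a_2,a_3)$ be a triple of nonzero elements of $\Q/\Z$, of order $N$. We always assume that $3\mid N$ and $27\nmid N$. Let $k_\ba\subset\Q(\zeta_N)$ be the field fixed by those elements of $(\Z/N\Z)^\times$ that permute the $a_i$.

Put $U=\PP^1\setminus\{0,1,\infty\}$, with standard loops satisfying $g_0g_1g_\infty=1$. By Levelt's theorem \cite[Theorem 3.5]{BH}, there is a unique local system of rank three in which $g_1-1$ has rank one and $g_0,g_\infty$ have characteristic polynomials $(X-1)^3$ and $\prod(X-e(a_i))$. It is irreducible, and $g_0^{-1},g_\infty$ are given by companion matrices. The same holds modulo $\ell$ if no $a_i$ has order a power of $\ell$.

By uniqueness, this local system is isomorphic to its conjugates under $G_{k_\ba}$. The intertwining maps are unique up to scalars and preserve the line fixed by $g_0$. So there is exactly one extension $\cH_\ba$ to $U_{k_\ba}$ in which the decomposition group at $0$ acts trivially on this line. That group acts on the graded pieces for $g_0$ by $1,\epsilon^{-1},\epsilon^{-2}$. For $t\in U(\Q)$, let $\rho_{\ba,t}$ be the representation of $G_{k_\ba}$ on the fibre at $t$.

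Uniqueness also gives $\cH_\ba^c\cong\cH_{-\ba}\cong\cH_\ba^\vee(-2)$, so $\rho_{\ba,t}$ is polarized. If no $a_i$ has order a power of $\ell$, the stable lattice in $\cH_\ba$ is unique up to scaling, and we use it to define $\rhobar_{\ba,t}$. This reduction is then polarized even before semisimplification, and
\begin{equation}\label{cong}
\rhobar_{\ba,t}\cong\rhobar_{\bb,t}\ \text{ over }k_\ba k_\bb,\quad\text{if $\ba-\bb$ has order a power of $\ell$.}
\end{equation}

\begin{lemma}\label{system}
Over $\Q(\zeta_N)$, the semisimplifications of the $\rho_{\ba,t}$ form a system. The sheaf $\cH_\ba$ is lisse on $U$ over $\cO_{k_\ba}[1/N\ell]$.
\end{lemma}

\begin{proof}
Let $\cL_i$ be the Kummer sheaf of $1-x_i$ with monodromy $e(a_i)$ at infinity. Put $\cL=\cL_1\otimes\cL_2\otimes\cL_3$ and
$$
X_t=\{x_1x_2x_3=t,\ x_i\neq1\}.
$$
The closure of $X_t$ in $(\PP^1)^3$ is smooth over $U_\Z$. Its boundary is a relative normal crossings divisor, made up of the six lines $\{x_i=0,\,x_j=\infty\}$ and the three curves $x_i=1$. The sheaf $\cL$ has nontrivial monodromy along each of them, and $X_t$ is affine with Euler characteristic $3$. Hence $H^*_c(X_t,\cL)=H^*(X_t,\cL)$ is concentrated in degree $2$, and defines a lisse sheaf of rank three on $U$ over $\Z[\zeta_N,1/N\ell]$. Its fibres are summands of $H^2$ of smooth projective surfaces, and its Frobenius traces are character sums independent of $\iota$.

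This sheaf is the multiplicative convolution of the $\cL_i$, so it has the required local monodromy \cite[Theorem 8.4.2]{Ka}. Each $\cL_i$ has no compactly supported cohomology on $\mathbb A^1\setminus\{1\}$. Mayer--Vietoris therefore shows that $H^*_c(X_0,\cL)$ is the trivial line in degree $2$. The family is affine with smooth total space, so by Artin's vanishing theorem its degree $2$ direct image with compact supports has no punctual sections. Thus this line injects into the invariants of $g_0$, and our sheaf is $\cH_\ba$. Lissity descends because $\Q(\zeta_N)/k_\ba$ is unramified outside $N$.

Finally, $\log g_0$ has type $(-1,-1)$ on the limit mixed Hodge structure, and $(\log g_0)^2\neq0$. The Hodge numbers are therefore $1,1,1$, for $\ba$ and for all its conjugates.
\end{proof}

\subsection{Local behaviour}
At primes dividing $N$ we use the following observation.

\begin{lemma}\label{chart}
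Let $R\supset\Z[\zeta_N,1/\ell]$ be a strictly henselian discrete valuation ring, and let $t\neq0,1$ lie in its fraction field. Let $Y$ be a smooth separated $R$-scheme of finite type, with generic fibre open in $X_t$ and special fibre $Y_s$. Suppose that $\cL$ extends to a lisse sheaf on $Y$, and that $H^2_c(Y_s,\cL)\to H^2(Y_s,\cL)$ has rank three. Then inertia acts trivially on the fibre of $\cH_\ba$ at $t$.
\end{lemma}

\begin{proof}
By smoothness the nearby cycles are $\cL|_{Y_s}$. The given map thus factors equivariantly as
$$
H^2_c(Y_s,\cL)\to H^2_c(X_t,\cL)\to H^2(X_t,\cL)\to H^2(Y_s,\cL),
$$
and the first arrow must be onto.
\end{proof}

Recall also that, for a prime $r$, the substitution $z=1+(1-\zeta_r)w$ turns
\begin{equation}\label{AS}
z^r=1+(1-\zeta_r)^rf
\end{equation}
into a cover that is \'etale in residue characteristic $r$. The corresponding Kummer sheaf reduces to an Artin--Schreier sheaf $\cL_\psi(f)$, with $\psi$ nontrivial.

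\begin{lemma}\label{local}
\begin{enumerate}
\item Let $v\nmid N\ell$ be a prime of $k_\ba$. If $t$ reduces to a point of $U$, then $\rho_{\ba,t}$ is unramified at $v$. If $t$ meets $x\in\{0,1,\infty\}$ with multiplicity $m$, then inertia acts tamely, with a generator acting as $g_x^m$. If $x=0$, then $\rho_{\ba,t}$ is special at $v$.
\item Let $3^{k_i}$ exactly divide the order of $a_i$, and put $\delta=\sum_{k_i>0}(k_i+\frac12)\le\frac{15}2$. Suppose that $\ell\neq3$ and $\nu_3(t)>\delta$. Let $v\mid3$ be a prime of $\Q(\zeta_N)$, with ramification index $e_v$. Then $\rho_{\ba,t}$ is special at $v$, and a generator of tame inertia acts as $g_0^m$ with $m=e_v(\nu_3(t)-\delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cO$ be the completed ring of integers at $v$. By Abhyankar's lemma, every connected finite \'etale cover of $\cO[[\tau]][1/\tau]$ is split by an unramified extension of $\cO$ and a root of $\tau$. Taking $\tau$ to be a local parameter at $x$ gives (1).

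For (2), put $\varpi_i=3^{k_i}(1-\omega)$ if $k_i>0$, and $\varpi_i=1$ otherwise. Substitute $x_i=\varpi_iy_i$ and $t=\varpi_1\varpi_2\varpi_3\tau$, so that $y_1y_2y_3=\tau$. If $a_i$ has order $3^{k_i}n$ with $k_i>0$, the $j$th term of the binomial series for
$$
(1-\varpi_iy_i)^{1/(3^{k_i-1}n)}
$$
has valuation at least $j+\frac12$ for $j\ge1$, with equality for $j=1$. By \eqref{AS}, the sheaf $\cL_i$ extends over the special fibre, and reduces to $\cL_\psi(\pm y_i)$. If $k_i=0$, it reduces to a nontrivial Kummer sheaf of $1-y_i$.

The convolution of these reductions is a hypergeometric sheaf of type $(3,j)$, with $j\le2$ and disjoint characters. It has rank three, and the convolutions with and without compact supports agree \cite[Theorem 8.4.2]{Ka}. By Lemma \ref{chart}, $\cH_\ba$ is unramified at the generic point of the special fibre of the $\tau$-line. By purity of the branch locus it is lisse on $\cO[[\tau]][1/\tau]$, and we conclude as in (1).
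\end{proof}

In particular, if $\nu_3(t)\geq8$, the system of Lemma \ref{system} is Steinberg above $3$, and all its members are special there.

\section{A Frey representation of dimension three}\label{three}

In this section we take a solution as in Lemma \ref{rank2}, with $3\mid C$. Put
$$
\ba_0=\left(\tfrac19,\tfrac49,\tfrac79\right),\qquad t=\frac{A^3+B^3}{A^3}.
$$
Then $k_{\ba_0}=K$, $1-t=(-B/A)^3$ and $\nu_3(t)=p\,\nu_3(C)$. For this triple, $g_1$ has order $3$ and $g_\infty^3$ is the scalar $\omega$. By Lemma \ref{local}, away from $\ell$ there is no ramification at primes dividing $B$. At primes dividing $A$, inertia acts through one of the two cubic Kummer characters of $A$, the same one at every prime. Calling it $\kappa$, we define
$$
\rho=\rho_{\ba_0,t}\otimes\kappa^{-1}:G_K\to\GL_3(\Qbar_\ell).
$$
This representation is polarized, because $\kappa^c=\kappa^{-1}$, and it is unramified outside $3qC\ell$. At primes dividing $qC$ but not $3\ell$, it is special up to the unramified twist by $\kappa^{-1}$. Our normalization makes $(\det\cH_{\ba_0})(3)$ a cubic Kummer sheaf of $1-t$. Hence $\det\rho=\epsilon^{-3}$.

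\begin{lemma}\label{trace}
Let $v\nmid qC$ be a prime of $K$ whose norm is a prime congruent to $1$ modulo $9$. Then $b_v=\iota\tr\rho(\mathrm{Frob}_v)$ is independent of $\iota$ (for $v\nmid\ell$), lies in $\sqrt{-3}\,\Z[\omega]$, and satisfies $|b_v|\le3\Nv$.
\end{lemma}

\begin{proof}
As $v$ splits in $\Q(\zeta_9)$, strict purity gives the independence and the bound. The companion matrices have entries in $K$, so $\rho$ depends only on $\iota^{-1}|_K$, and $b_v\in K$. It is integral at primes not dividing $\Nv$ by compactness, and at the others because the Hodge--Tate weights are nonnegative.

For $\ell=3$, the sheaf $\cL$ has constant reduction. The surface $X_t$ is a split torus with three copies of $\Gm$ removed, and these meet in rational points. So its cohomology modulo $3$ is built from Tate twists, and the semisimplified reduction of $\rho$ is trivial over $\Q(\zeta_9)$. Thus $b_v\equiv3\pmod{\sqrt{-3}}$.
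\end{proof}

Now take $\ell=p$. Since $p\nmid qC$, strict purity shows that $\rho$ is crystalline at $p$. At a prime dividing $C$ but not $3q$, the valuation of $t$ is a multiple of $p$, and $g_0^p\equiv1\pmod p$. Hence $\rhobar$ is unramified outside $3pq$. Note that this includes the prime $2$.

\begin{lemma}\label{irred}
The restriction of $\rhobar$ to $G_{K(\zeta_p)}$ is absolutely irreducible.
\end{lemma}

\begin{proof}
By Lemma \ref{local}(2), the image of inertia at $3$ contains a scalar multiple of $g_0^m$, where $m=6p\,\nu_3(C)-45$ is prime to $p$. This is a single Jordan block, and it lies in the image of $G_{K(\zeta_p)}$. By Clifford's theorem it is enough to prove that $\rhobar$ is irreducible.

Suppose it is not. Since $\rhobar$ is polarized and has the same image as $\rhobar^c$, it has stable subspaces of both dimensions $1$ and $2$. The Jordan block forces them to be nested, so $\rhobar$ is triangular.

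Let $\theta$ be the quotient of a diagonal character by the next one. It is unramified outside $p$, and equals $\overline\epsilon$ on $G_{\Q_3(\zeta_9)}$. By Fontaine--Laffaille theory and class field theory, $\theta((x))=x^a\overline x^{\,b}$ in $\overline\F_p$ for $x\in K^\times$ prime to $p$, where $|a|,|b|\le2$ and we normalize so that $\overline\epsilon((x))=x\overline x$. Taking $x=-\omega$ gives $6\mid a-b$, so $a=b$. Taking $x=\sqrt{-3}$ gives $3^a\equiv3\pmod p$, so $a=1$. Therefore
$$
\rhobar^{\,\mathrm{ss}}=\chi\otimes(1\oplus\overline\epsilon^{-1}\oplus\overline\epsilon^{-2}),
$$
and the determinant shows that $\chi^3=1$.

By Lemma \ref{rank2}(3), there is a prime $v\nmid qC$ of norm $19$ or $37$. For some cube root of unity $\zeta$, a prime above $p$ divides $b_v-\zeta(1+\Nv+\Nv^2)$. By Lemma \ref{trace} this is a nonzero element of $\Z[\omega]$ of norm at most $1518^2<p$, a contradiction.
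\end{proof}

\begin{prop}\label{lower}
There is a system $\{\sigma_\iota\}$ over $K$, unramified outside $3q$ and Steinberg at $3$, with a $p$-adic member $\sigma_p$ that lifts $\rhobar$ and is isomorphic to $\rho$ on the inertia groups above $3q$.
\end{prop}

\begin{proof}
We use the following result, which is \cite[Theorem 5.2.1]{BG} with its potential automorphy hypothesis supplied by \cite[Theorem 4.5.1]{BLGGT}. Consider a finitely ramified, regular, odd polarized $p$-adic representation of dimension $n$, over a CM field not containing $\zeta_p$, with $p>2n+2$. Assume it is potentially diagonalizable at $p$, and that its reduction is irreducible after adjoining $\zeta_p$. Let $\Sigma$ be a finite set of primes containing $p$ and those at which the field or the reduction ramifies. Then the reduction has a polarized lift, unramified outside $\Sigma$, which lies above $\Sigma$ on the same components of the local lifting rings (potentially crystalline ones at $p$) as the given representation. The primes in $\Sigma$ need not split in the CM field.

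Our $\rho$ is in the Fontaine--Laffaille range, so it is potentially diagonalizable \cite[Lemma 1.4.3]{BLGGT}. Take $\Sigma$ to be the set of primes dividing $3pq$, and call the lift $\sigma_p$. It is crystalline with weights $0,1,2$, and it belongs to a system by \cite[Theorem 5.5.1]{BLGGT}. Above $3q$, both $\rho$ and $\sigma_p$ are pure, hence smooth points of one component. They are therefore isomorphic on inertia \cite[Lemmas 1.3.2 and 1.3.4]{BLGGT}.
\end{proof}

\section{Finishing the proof of Theorem \ref{main1}}\label{proof1}

We show that for $q=1$ a $3$-adic member of this system cannot exist. The first lemma will also be used for $q\geq5$.

\begin{lemma}\label{frattini}
Suppose that $q=1$, or that $q\geq5$ is a prime outside $P$. Then $G_{K_3}$ surjects onto every pro-$3$ quotient of $G_K$ that is unramified outside $3q$.
\end{lemma}

\begin{proof}
Otherwise its image lies in a normal subgroup of index $3$. By Kummer theory, the map from $\Z[\omega,1/3q]^\times$ to $K_3^\times$, both taken modulo cubes, then has nontrivial kernel. This kernel contains an eigenvector for complex conjugation.

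A unit of $K_3$ is a cube precisely when it is $\pm1$ modulo $9$. The plus eigenspace is generated by $3$ and $q$, so it meets the kernel only if $q$ is a prime congruent to $\pm1$ modulo $9$. The minus eigenspace is generated by $\omega$ and, if $q$ splits, by $\vartheta/\overline\vartheta$, where $\vartheta=(u+3w\sqrt{-3})/2$ and $4q=u^2+27w^2$. Since $\vartheta/\overline\vartheta\equiv1+6w\sqrt{-3}/u\pmod9$, it meets the kernel only if $3\mid w$. In both cases $q\in P$.
\end{proof}

We need a classical construction. Let $M$ be a field containing $\omega$, and let $a,b\in M^\times$ be independent modulo cubes. Let $\tau$ generate $\Gal(M(\sqrt[3]a)/M)$, and suppose that $b$ is the norm of $\beta\in M(\sqrt[3]a)$. Then
$$
H_{a,b}=M\bigl(\sqrt[3]a,\sqrt[3]b,\sqrt[3]{\beta/\tau\beta}\bigr)
$$
is Galois over $M$, with group the Heisenberg group of order $27$ and exponent $3$. Taking $M=K$, $(a,b)=(\omega,3)$ and $\beta=2-\zeta_9-\zeta_9^{-1}$ gives such an extension $L_0/K$, unramified outside $3$.

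Abrashkin \cite{Ab} has studied the ramification of extensions of exponent $p$ and small nilpotency class in general. The case we need can be done by hand.

\begin{lemma}\label{different}
If $L/K_3$ is finite and Galois, with group of exponent dividing $3$ and class at most $2$, then the different of $L/\Q_3$ has $\nu_3\le25/9$.
\end{lemma}

\begin{proof}
Let $M$ be the maximal unramified extension of $K_3$. We use the upper numbering over $M$. Recall that over a $3$-adic field containing $\omega$, with absolute ramification index $e$, a cubic Kummer extension has break at most $3e/2$. For the cube root of a principal unit of level $i<3e/2$, the break is at most $3e/2-i$, with equality if $3\nmid i$.

The image of $K_3^\times$ in $M^\times/M^{\times3}$ has basis $2,\omega,3$, with breaks $1,2,3$. Let $V\cong\F_3^3$ be the Galois group of the resulting extension of $M$. Since $M$ has trivial Brauer group, the extensions $H_{2,\omega}$, $H_{2,3}$ and $H_{\omega,3}$ of $M$ exist.

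Let $a\in\{2,\omega\}$ have break $s$. Over $M(\sqrt[3]a)$, where $e=6$, the unit $\beta/\tau\beta$ has level at least $s$, so its cube root has break at most $9-s$. The cube root of $b$ has break at most $s+3(3-s)\le9-s$. By Herbrand's function, the breaks of $H_{a,b}/M$ are at most
$$
s+\frac{9-2s}3=3+\frac s3 .
$$

Let $G$ be the Galois group over $M$ of the compositum of $L$ and these three fields. It has exponent $3$ and class $2$, and its commutator pairing factors through $\bigwedge^2V$. The pairings of the three Heisenberg quotients form a basis of the dual of $\bigwedge^2V$. Hence $[G,G]$ injects into the product of their centres.

For $u>3$ we have $G^u\subset[G,G]$. It follows that $|G^u|\le3$ for $u>10/3$, and that $G^u=1$ for $u>11/3$. In the valuation of $M$, the different of the compositum is therefore
$$
\int_{-1}^\infty\left(1-|G^u|^{-1}\right)du\le\frac{13}3+\frac29=\frac{41}9 .
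$$
Finally, $\frac{41}{18}+\frac12=\frac{25}9$.
\end{proof}

\begin{prop}\label{none}
There is no continuous irreducible $\sigma:G_K\to\GL_3(\Qbar_3)$ that is unramified outside $3$ and is a twist of a special representation at $3$.
\end{prop}

\begin{proof}
We use Poitou's unconditional bound \cite{Po} for a totally imaginary field of degree $n$ and discriminant $d$:
\begin{equation}\label{poitou}
\frac1n\log|d|\geq\gamma+\log4\pi-6.860404\,n^{-2/3},\qquad \gamma+\log4\pi=3.10823\ldots
\end{equation}

Let $L$ be the compositum of $L_0$ and the field cut out by the projectivization of $\overline\sigma^{\,\mathrm{ss}}$, and put $G=\Gal(L/K)$. Since $\epsilon$ is trivial modulo $3$ on $G_K$, the projective image of $G_{K_3}$ under $\overline\sigma^{\,\mathrm{ss}}$ is unipotent. So it has exponent dividing $3$ and class at most $2$. The same is then true of the decomposition group in $G$. By Lemma \ref{different}, the left side of \eqref{poitou} for $L$ is at most $\frac{25}9\log3<3.05171$. This gives $[L:\Q]<1340$, and hence $[L:L_0]\le24$.

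Let $G_1$ be the smallest normal subgroup of $G$ with quotient a $3$-group. Then $|G_1|\le24$, so $G_1$ is solvable, and it has no quotient of order $3$. By Lemma \ref{frattini}, $G/G_1$ has exponent $3$.

Suppose that $G_1\neq1$. Then it has a quotient $W$ that is a simple $\F_\ell[G/G_1]$-module, with $\ell\neq3$ and $|W|\le24$. The order of $\GL(W)$ is not divisible by $27$. So $G/G_1$ acts on $W$ through an abelian group $Z$, which is cyclic by simplicity and has order $1$ or $3$. By the Schur--Zassenhaus theorem, $W\rtimes Z$ is a quotient of $G$. Inertia groups are $3$-groups, so we get an everywhere unramified abelian extension, with group $W$, of a cyclic extension $K'/K$ of degree $|Z|$.

As $K$ has class number one, $|Z|=3$, and so $|W|\geq4$. The break of $K'/K$ at $3$ is at most $3$, so $K'$ has root discriminant at most $3^{11/6}$. We thus have a field of degree at least $24$ for which the left side of \eqref{poitou} is below $2.02$. The right side exceeds $2.28$, a contradiction.

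Hence $G$ is a $3$-group, and the projective image of $\sigma$ is pro-$3$. By Lemma \ref{frattini} it equals the projective image of $G_{K_3}$, so $\sigma$ is reducible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Every $n\geq3$ is divisible by $4$ or by an odd prime. By Theorem \ref{old}, we may assume that $n=p>10^9$ is prime. Lemma \ref{rank2}(1) gives $3\mid C$. A $3$-adic member of the system in Proposition \ref{lower}, with $q=1$, then contradicts Proposition \ref{none}.
\end{proof}

\section{Automorphy}\label{aut}

For $q\geq5$ the discriminant bounds are too weak. Instead we will show that the system in Proposition \ref{lower} is automorphic over $K$. Here \emph{automorphic} means attached to a conjugate self-dual cuspidal representation of $\GL_3$ of weight zero.

\subsection{Lifting theorems}
We use the notion of an adequate subgroup $H\subset\GL_3(\overline\F_\ell)$ from \cite{Th17,GHT}: the semisimple elements of $H$ span the matrix algebra $\ad$, and
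$$
H^1(H,\overline\F_\ell)=H^1(H,\ad/\overline\F_\ell)=0 .
$$
For $\ell\geq11$ every finite irreducible subgroup is adequate. For $\ell=3$ the same holds, unless $H$ has a normal abelian subgroup of index $3$ or has projective image $\mathrm{PSL}_2(9)$ \cite[Theorems 1.1 and 1.7]{GHT}.

\begin{prop}\label{lift}
Let $L$ be an imaginary CM field, and let $\rho_1,\rho_2:G_L\to\GL_3(\Qbar_\ell)$ be polarized and finitely ramified. Suppose that $\rhobar_1\cong\rhobar_2$, that $\rhobar_1(G_{L(\zeta_\ell)})$ is adequate, and that $\rho_1$ is automorphic. Then $\rho_2$ is automorphic in each of the following cases.
\begin{enumerate}
\item $\ell\geq11$, $\zeta_\ell\notin L$, and above $\ell$ both representations are potentially crystalline with weights $0,1,2$.
\item $\ell=3$, $\omega\in L$, and above $3$ the system of $\rho_1$ is Steinberg and $\rho_2$ is special.
\end{enumerate}
\end{prop}

\begin{proof}
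For $\ell\geq5$, Bartlett, Le Hung and Levin \cite[Theorem 1.1]{BLL} prove that every potentially crystalline three-dimensional representation with weights $0,1,2$ is potentially diagonalizable. So (1) is a case of \cite[Theorem 4.2.1]{BLGGT}.

For (2) we run the patching argument of Taylor \cite[Theorem 4.1]{Tay}, with the local rings away from $3$ and the Taylor--Wiles level structures of \cite[\S\S3--5]{Th12}. These are available when $\ell$ divides the dimension \cite[\S7]{Th17}. We give the three points at which our situation differs.

First make a solvable base change, preserving the residual image $H$ and the number $3^s$ of roots of unity of $3$-power order in $L$. We may then assume that $L/L^+$ is unramified at finite places. We may also assume that every place $v$ above $3$, or at which $\rho_1$ or $\rho_2$ ramifies, is split over $L^+$, with trivial local residual representation. For such $v\nmid3$, we may assume that inertia acts unipotently and that $3^{s+2}\mid\Nv-1$. Let $T$ be the set of places of $L^+$ below these places, and let $\cO$ be a large coefficient ring with residue field $k$.

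\smallskip\noindent\emph{The places above $3$.}
Take the definite unitary group of \cite[\S3.3]{CHT} that is the unit group of a division algebra at each place above $3$, with maximal compact level there and trivial weight. The forms congruent to $\rho_1$ have base change an unramified twist of Steinberg above $3$. Their Galois representations are thus unramified twists of special ones, and $\rho_1$ is among them.

For $v\mid3$, let $R_v$ be the reduced flat quotient of the lifting ring whose points are of this kind. Its generic fibre is the image of the space of such lifts equipped with their flag. Put $d=[L_v:\Q_3]$. Beyond the flag and the twist, a point of this space consists of two cocycles in $Z^1(\epsilon)$ and a corner entry. The corner entries form a torsor under $Z^1(\epsilon^2)$, since $H^2(\epsilon^2)=0$. So the space is smooth, of dimension
$$
3+1+2(d+2)+(d+1)=9+3d .
$$
It is geometrically connected, by an argument of Geraghty \cite{Ge}. As the residual representation is trivial, we may conjugate any point into triangular form, contract it to its diagonal by $\mathrm{diag}(z^2,z,1)$, and then remove the twist. Hence $R_v$ has geometrically irreducible generic fibre of the dimension required for patching.

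\smallskip\noindent\emph{Stabilizers.}
We use no auxiliary place to make the level small, and argue instead as in \cite{KW2}. The eigenvalues of an element of a stabilizer are roots of unity of degree at most $3$ over $L$. Their $3$-parts therefore have order dividing $3^{s+1}$.

At the places of $T$ away from $3$, Taylor's argument compares the trivial character of the Iwahori subgroup with one given by three distinct characters of $3$-power order. We take these to be the three characters of order dividing $3$. They are trivial on stabilizers because $3^{s+2}\mid\Nv-1$. So the two spaces of forms are $\cO$-free on the same double cosets, and have the same reduction.

At level $n$ we take Taylor--Wiles places with $3^{n+s+1}\mid\Nv-1$, and use diamond operators in the quotient of order $3^n$ of each residue multiplicative group. Stabilizers map trivially to these quotients. The spaces of forms are therefore free over the group ring of the diamond operators, as required.

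\smallskip\noindent\emph{Taylor--Wiles places.}
The treatment of $\zeta_\ell\in L$ follows Thorne \cite{Th17}. Extend the residual representation to $G_{L^+}$ as in \cite{CHT}. For a Taylor--Wiles set $Q$, the $T$-framed deformation ring is generated over the product of the local rings by
$$
h^1_{Q}-h^0(G_{L^+},\ad(1))+\#Q-3[L^+:\Q]
$$
elements, where $h^1_Q$ is the dimension of the dual Selmer group \cite[Lemma 2.3.4]{CHT}. Patching requires the first two terms to have sum at most $0$. Since $L=L^+(\omega)$, the scalars in $\ad(1)$ are invariant, and $h^0=1$. So it suffices to arrange $h^1_Q\le1$.

Put $L_n=L(\zeta_{3^{n+s+1}})$, and let $L_n'$ be its extension cut out by $\rhobar_1$. Adequacy gives $\Gal(L_n'/L_n)=H$ and $H^1(H,\ad)=0$. Hence
$$
H^1(\Gal(L_n'/L^+),\ad(1))=H^1(\Gal(L_n/L^+),k)
$$
has dimension one. Any other class $\phi$ is nonzero on $G_{L_n'}$. As semisimple elements span $\ad$, there is a semisimple $h\in H$ with an eigenprojector $e_h$ such that $\tr(e_h\phi(G_{L_n'}))\neq0$. So some $g\in G_{L_n}$ above $h$ has $\tr(e_h\phi(g))\neq0$. A place with Frobenius close to $g$ removes $\phi$ from the dual Selmer group. We thus reach $h^1_Q\le1$ with $\#Q$ independent of $n$.

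\smallskip
With these inputs, Taylor's argument shows that the space of forms has full support over the global deformation ring. As $\rho_2$ is a point of that ring, it is automorphic.
\end{proof}

\subsection{A chain of congruences}
Fix a large prime $r\equiv1\pmod3$, and let $g$ have order $3$ modulo $r$. Call $t\in\Q$ \emph{admissible} if $\nu_3(t)\geq8$ and $\nu_r(t)=\nu_r(1-t)=0$. We consider the following two rows of triples.
\begin{equation}\label{rows}
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c}
\ba&\ba'&\be\\ \hline
(\frac19,\frac49,\frac79)&(\frac13,\frac13,\frac13)&\frac1r(1,g,g^2)\\
(\frac23,\frac23,\frac16)&(\frac13,\frac23,\frac12)&\frac1r(1,-1,0)
\end{array}
\end{equation}
In each row, \eqref{cong} links the four triples $\ba$, $\ba+\be$, $\ba'+\be$, $\ba'$ by congruences modulo $r$, $3$ and $r$ respectively.

\begin{lemma}\label{big}
Suppose that $r$ exceeds an absolute constant. Consider any of these six congruences, and a number field $L$ over which it is defined. For all but finitely many $t\in U(\Q)$, the residual image of $G_L$ is adequate.
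\end{lemma}

\begin{proof}
Let $\Gamma$ be the projective geometric monodromy group modulo $\ell\in\{3,r\}$. It is irreducible, and its order is divisible by $r$, on account of $g_0$ or $g_\infty$.

Suppose that $\Gamma$ permutes three independent lines. The unipotent $g_0$ must permute them cyclically, so $\ell=3$. The eigenvalues of $g_\infty$ are then distinct, and no two are negatives of each other, so $g_\infty$ fixes each line. Hence $g_1$ permutes the lines cyclically, which is impossible as $g_1-1$ has rank one. Thus $\Gamma$ is primitive. By Mitchell's classification \cite{Mi}, it has a unique minimal normal subgroup $\Gamma_0$, of index at most $3$. This subgroup is irreducible and simple, of type $\mathrm{PSL}_2$, $\mathrm{PSL}_3$ or $\mathrm{PSU}_3$.

If the projective image at $t$ contains $\Gamma_0$, the image is adequate by the results of \cite{GHT} recalled above. Otherwise $t$ lifts to an $L$-point on one of finitely many geometrically connected covers of $\PP^1$, each having geometric monodromy group $\Gamma$. By Frohardt and Magaard \cite{FrM}, only finitely many simple groups, apart from cyclic and alternating ones, are composition factors of monodromy groups of covers of genus at most one. As $r$ divides $|\Gamma_0|$, our covers have genus at least two for large $r$. Faltings' theorem completes the proof.
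\end{proof}

\begin{lemma}\label{cris}
If $t$ is admissible and $\bb$ is one of $\ba$, $\ba'$, $\ba+\be$, $\ba'+\be$, then the $r$-adic representation $\rho_{\bb,t}$ is potentially crystalline above $r$.
\end{lemma}

\begin{proof}
By strict purity it suffices to show that, for $\ell\neq r$, inertia at $r$ has finite image. For $\ba$ and $\ba'$ this is Lemma \ref{local}(1).

In the other cases write $\be=\frac1r(n_1,n_2,n_3)$. The part of $\cL$ of order $r$ is a Kummer sheaf of $h=\prod(1-x_i)^{n_i}$. We work over a large finite extension of $\Q_r^{\mathrm{ur}}$, and put $\varpi=(1-\zeta_r)^r$. We will give three disjoint charts, with integral coordinates $y_1,y_2$, on each of which a constant multiple of $h$ has the form in \eqref{AS}.

In the first row, the critical points $\xi$ of $h$ on $X_t$ are given by
$$
\xi_i=\frac z{z+n_i},\qquad z^3=t\prod(z+n_i).
$$
Modulo $r$ the last equation is $(1-t)z^3=t$. So there are three critical points, distinct and nondegenerate on the special fibre of $X_t$. About each, put $x_i=\xi_i+\varpi^{1/2}y_i$ for $i=1,2$. Then $\cL$ reduces to $\cL_\psi(f(y_1,y_2))$ on $\mathbb A^2$, with $f$ a nondegenerate quadratic form.

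In the second row, $h=(1-x_1)/(1-x_2)$. On the chart $x_1=\varpi y_1$, $x_2=\varpi y_2$, the sheaf $\cL$ reduces to
$$
\cL_\psi(y_2-y_1)\otimes\cL_{\chi^{-1}}(y_1y_2)\quad\text{on }\Gm^2,
$$
where $\cL_\chi$ is the nontrivial Kummer sheaf given by the third parameter. The restriction of $h$ to $x_3=1$ has two nondegenerate critical points $x_1=\xi$, the roots of $\xi^2-2t\xi+t$. They are distinct modulo $r$, and $\xi$, $\xi-1$, $\xi-t$ are units. On the two charts $x_1=\xi+\varpi^{1/2}y_1$, $x_3=1+\varpi y_2$, the sheaf reduces to
$$
\cL_\psi(c_1y_1^2+c_2y_2)\otimes\cL_\chi(y_2)\quad\text{on }\mathbb A^1\times\Gm,\qquad c_1c_2\neq0 .
$$

On every chart the reduced sheaf is that of a product of two Gauss sums. So $H^2_c\to H^2$ is an isomorphism of lines. Glue the three charts along their generic fibres. The result is separated, because the charts have no integral point in common, and Lemma \ref{chart} applies.
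\end{proof}

\begin{prop}\label{auto}
Let $r\equiv1\pmod3$ be a sufficiently large prime. For all but finitely many admissible $t$ with $\nu_r(1+t)=0$, the representations $\rho_{\ba_0,t}$ are automorphic over $K$.
\end{prop}

\begin{proof}
For admissible $t$, each $\rho_{\bb,t}$ is irreducible on every open subgroup. By solvable base change and descent \cite[Lemma 2.2.2]{BLGGT}, its automorphy over an imaginary abelian field containing $k_\bb$ does not depend on that field. By Lemma \ref{system}, it does not depend on $\iota$ either.

We first claim that in each row of \eqref{rows}, for all but finitely many admissible $t$, the automorphy of $\rho_{\ba',t}$ implies that of $\rho_{\ba,t}$. For the congruence modulo $3$, apply Proposition \ref{lift}(2) over $\Q(\zeta_{9r})$. For the two congruences modulo $r$, let $\bb=\ba+\be$ or $\ba'+\be$. The entries of $\bb$ are permuted by a multiplier congruent to $g$ modulo $r$ in the first row, and to $-1$ in the second. So $k_\bb(i)$ does not contain $\zeta_r$, and Proposition \ref{lift}(1) applies over this field. Lemmas \ref{local}, \ref{big} and \ref{cris} supply the remaining hypotheses. This proves the claim.

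Next put $\phi(t)=-4t/(1-t)^2$. If $t$ is admissible and $\nu_r(1+t)=0$, then $\phi(t)$ is admissible. We have $\phi(t)=4s(1-s)$ with $s=t/(t-1)$. The identities of Clausen and Gauss give
$$
{}_3F_2\left(\tfrac13,\tfrac23,\tfrac12;1,1;4s(1-s)\right)={}_2F_1\left(\tfrac13,\tfrac23;1;s\right)^2 ,
$$
and the ${}_2F_1$ on the right is a period of $E_s:y^2+xy+\frac s{27}y=x^3$. The two irreducible local systems are therefore isomorphic, and both are normalized at $s=0$ in the same way. Hence
$$
\rho_{(\frac13,\frac23,\frac12),\phi(t)}\cong\mathrm{Sym}^2H^1(E_s),
$$
which is automorphic by \cite{BCDT,GJ}. By the claim, so is $\rho_{(\frac23,\frac23,\frac16),\phi(t)}$, with finitely many exceptions.

The sheaf $\phi^*\cH_{(\frac23,\frac23,\frac16)}$ has regular unipotent monodromy at $0$ and $\infty$, and trivial monodromy at $-1$. Its monodromy at $1$ is $\omega$ times a transvection. By uniqueness, it is the twist of $\cH_{(\frac13,\frac13,\frac13)}$ by a cubic Kummer sheaf of $1-t$; this is Whipple's quadratic transformation. So $\rho_{(\frac13,\frac13,\frac13),t}$ is automorphic, and the claim for the first row finishes the proof.
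\end{proof}

\section{Finishing the proof of Theorem \ref{main2}}\label{proof2}

Fix a prime $q\geq5$. By Theorem \ref{main1}, any solution of \eqref{ABC} with $p$ odd has $p\nmid\alpha$. So Lemma \ref{rank2} applies for large $p$.

\begin{prop}\label{key}
If $p$ is sufficiently large in terms of $q$, and \eqref{ABC} has a solution with $3\mid C$, then $C$ is odd and $q\in P$.
\end{prop}

\begin{proof}
Suppose that there is a sequence of counterexamples with $p\to\infty$. We may assume that they share one curve $E$. As $\nu_3(j_F)=3-2p\,\nu_3(C)$, the image of inertia at $3$ on $E[p]$ has order divisible by $p$. So $E$ is potentially multiplicative at $3$, and has no complex multiplication.

By Serre's open image theorem \cite{Se}, the primes $r$ for which $4r-a_r(E)^2$ is three times a square have density zero. Fix a large prime $r\equiv1\pmod3$ outside this set, with $r>q$ and with $2$ not a cube modulo $r$. For large $p$, Lemma \ref{rank2}(3) gives $r\nmid C$ and $a_r(F)=a_r(E)$. The reduction of $F$ therefore has $j\neq0$, so $r\nmid AB$. Also $r\nmid2A^3+B^3$. Thus $t=1+B^3/A^3$ is admissible, and $\nu_r(1+t)=0$.

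Since $\nu_3(t)\geq p$, these $t$ eventually avoid the exceptions in Proposition \ref{auto}, and $\rho$ is automorphic over $K$. By Proposition \ref{lift}(1), the system of Proposition \ref{lower} then comes from a cuspidal representation $\pi$ of $\GL_3$ over $K$, of weight zero. It is unramified outside $3q$. Inertia acts unipotently above $q$, and also at $3$ after passing to $\Q_3(\zeta_9,\sqrt[3]2)$, which contains $\sqrt[3]A$. So the conductor of $\pi$ is bounded in terms of $q$, and there are finitely many possibilities for $\pi$. We may assume that $\pi$ is independent of $p$. Its Frobenius traces $a_v$, for $v\nmid3q$, are algebraic numbers with $|a_v|\le3\Nv$.

If $C$ is even, then $\rho$ is special at the prime $2$ of $K$, up to the twist by $\kappa^{-1}$. So $a_2\equiv\zeta(1+4+16)$ modulo a prime above $p$, with $\zeta^3=1$. As $|a_2|\le12$, this happens for only finitely many $p$. Our counterexamples must therefore have $q\notin P$.

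Let $v\nmid q$ have prime norm congruent to $1$ modulo $9$. For large $p$ we have $v\nmid C$, and $a_v\equiv b_v$ modulo a prime above $p$. By Lemma \ref{trace}, the numbers $b_v$ lie in a fixed finite subset of $\sqrt{-3}\,\Z[\omega]$. Hence $a_v$ lies in this subset too.

Let $\sigma$ be a $3$-adic member of the system of $\pi$. By Chebotarev's theorem, $\overline\sigma$ has trace zero on $G_{\Q(\zeta_9)}$. Traces of distinct irreducible representations are linearly independent, so the semisimplification of $\overline\sigma$ on this subgroup is three copies of one character. As $\Q(\zeta_9)/K$ is cyclic of degree $3$, the projective image of $\sigma$ is pro-$3$. By Lemma \ref{frattini} it equals the projective image of $G_{K_3}$. But $\sigma$ is irreducible, while its restriction to $G_{K_3}$ is triangular. This is a contradiction.
\end{proof}

Now take any solution with $p$ large. We compare the curve $E$ of Lemma \ref{rank2}(2) with the tables in \cite[Theorems 3.1--3.3]{BBF}, whose labels we use.

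Suppose that $3\mid C$. By Proposition \ref{key}, $q\in P$ and $E$ has conductor $36q$ or $72q$. The classes of these conductors in \cite[Corollary 3.4]{BBF} all have $q\in S_5\cup S_7\cup S_8\cup S'$. This includes the sporadic classes, for which $q\in\{5,7,13,73\}\subset S'$. Hence $q\in S_*$.

Suppose that $3\nmid C$. Then $F$ has tame, potentially good reduction at $3$, with $\nu_3(\Delta)=3$. So inertia at $3$ acts on $E[p]$ through a group of order $4$, and $E$ is not a quadratic twist of a curve semistable at $3$. Apart from the sporadic classes, this leaves the following families:
$$
18q.5,\ 72q.4,\ 72q.5\ \ (q\in S_5),\qquad 36q.2,\ 72q.6\ \ (q\in S_7),\qquad 36q.1\ \ (q\in S_8).
$$
The sporadic classes with $q=5$, namely $90c$, $360a$ and $360d$, are potentially multiplicative at $3$, and so are excluded. The other sporadic classes have $q\in\{7,13,17,19,73\}\subset S_*$. Hence again $q\in S_*$. This proves the first assertion of Theorem \ref{main2}.

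\section{Sets of primes and trivial solutions}\label{sets}

\subsection{The size of $S_*$}
Up to $x$, there are $O(\log x)$ primes in $S_8$, or in $S_1\cup S_2$ with $a\le4$. Every other prime of $S_*$ up to $x$ is a value, at some $d\ll\sqrt x$, of one of the $O(\log x)$ polynomials
$$
3d^2+2^a,\quad \frac{3d^2+1}4,\quad \frac{d^2+3^b}4,\quad d^2+4\cdot3^b,\quad d^2+16\cdot3^b,
$$
with $a$ even and $b$ odd. Each polynomial has two roots modulo every prime congruent to $1$ modulo $3$. By Selberg's sieve, each takes $O(\sqrt x/\log x)$ prime values in this range, uniformly in $a$ and $b$. This gives the bound $O(\sqrt x)$ and completes the proof of Theorem \ref{main2}.

\subsection{What remains}
For $q\in S_7\cup S_8$, one of $q$ and $q^2$ is a sum of two coprime cubes \cite[\S5.2]{BBF}. Equation \eqref{ABC} then has a solution with $C=1$ for every $p$, so these primes cannot be removed from $S_*$. They number $O(\sqrt x/\log x)$ up to $x$.

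The other primes of $S_*$ survive for two reasons. First, Proposition \ref{lift}(2) applies only when $3\mid C$, and this leaves $S_5$ untouched. Second, there are genuine obstructions in dimension three. If $q=(d^2+3^b)/4$ with $b$ odd, then
$$
\left(\frac{3^{(b+1)/2}+d}2\right)^3+\left(\frac{3^{(b+1)/2}-d}2\right)^3=3^{(b+3)/2}q .
$$
For $b\geq13$, this identity gives representations that are unramified outside $3q\ell$ and Steinberg at $3$, just like those of Proposition \ref{lower}. Our argument cannot distinguish them from the representations attached to a solution.

\end{document}
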